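\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\caE}{\mathcal E}
\newcommand{\caD}{\mathcal D}
\newcommand{\dd}{{\rm d}}
\newcommand{\e}[1]{{\rm e}^{#1}}

\begin{document}

\title{Universal behaviour of a 3D loop soup down to the diffusive scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Loop soups, XY model, Poisson-Dirichlet distribution, mesoscopic loops}

\begin{abstract}
The Poisson-Dirichlet conjecture concerns loops whose lengths are comparable to the volume. We prove that the same law governs much shorter loops in the loop representation of the classical XY model at low temperature. On the three-dimensional torus of side $L$, {\it all loops longer than $L^{2+\eps}$} can be matched with the elements of a PD(1) partition. The relative error is a negative power of $L$, and the matching fails with superpolynomially small probability. In particular, the loop lengths at each intermediate scale converge to a Poisson process with intensity $\dd\ell/\ell$. In dimension $d\geq4$ the result holds above $L^{d-1+\eps}$.

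The proof replaces the mean-field split-merge heuristics by a measure-preserving involution, which acts on almost any two links of the long loops however far apart they are.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

Many models of statistical physics can be written as gases of closed loops. In dimensions three and higher, their ordered phases are expected to contain macroscopic loops with Poisson-Dirichlet lengths. This conjecture goes back to \cite{GUW}. Ueltschi's notes \cite{Uel} formulate it for a wide range of models and explain it through a mean-field split-merge process. The rigorous results include the following:
\begin{itemize}
\item The Poisson-Dirichlet law holds for interchange processes on the complete graph \cite{Sch,BKLM}, and for annealed spatial permutations such as the ideal Bose gas \cite{BU,EP}.
\item The loop soups of spin $O(N)$ models have macroscopic loops \cite{QT}. For a wire model of XY type, the probability that distant sites form an even partition agrees with the conjecture \cite{BeU}.
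\item The interchange process on $\bbZ^d$ has infinite cycles at large times. This is due to Elboim and Sly for $d\geq5$ \cite{ES} and to Klippel for $d\geq3$ \cite{Kli}. Klippel also proves that the cycle lengths on the torus, divided by the volume, converge to a constant multiple of PD(1).
\end{itemize}

The last result is the closest to ours. Like the conjecture itself, it comes without a rate and does not describe the loops of length $L^a$ with $a<d$. Yet Nahum, Chalker, Serna, Ortu\~no, and Somoza \cite{NCSOS} predicted that the Poisson-Dirichlet form of the length distribution extends down to $L^2$, the length that a random walk needs to cross the system. Below $L^2$ they expect Brownian statistics instead.

We prove this extension, up to a factor $L^\eps$, for the loop soup of the three-dimensional XY model at fixed low temperature. We obtain the joint law of all the loops in this range, with power-law errors. To our knowledge, this is the first description of mesoscopic loop lengths in a lattice model with short-range interactions.

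Several ingredients are borrowed. Lemmas \ref{lem walk} and \ref{lem neg}, and the induction over sets of pins in Section \ref{sec geometry}, are adapted from \cite{Kli}, which builds on a preprint about the Heisenberg ferromagnet \cite{OAI}. The idea of regluing arcs by a uniform permutation is also in \cite{Kli}, where it is applied to a slowly growing number of nearby sites. The counting of sparse sets follows R\'ath \cite{Rath}, and the involution is Fomin's \cite{Fom}. The main new point is that this involution is available {\it simultaneously for all pairs} among almost $L$ links spread over the torus. All the adapted statements are proved below.

The model is defined in Section \ref{sec model} and the theorem is stated in Section \ref{sec universal}. Section \ref{sec pairings} collects general facts about random pairings. Section \ref{sec geometry} shows that long loops fill the torus, apart from small holes. The split-merge moves are constructed in Section \ref{sec split}, and they yield the Poisson-Dirichlet distribution in Section \ref{sec PD}. Consequences are drawn in Section \ref{sec conseq}.

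\section{The loop soup model}
\label{sec model}

Let $\Lambda=(\bbZ/L\bbZ)^d$ with $d\geq3$, and let $V=L^d$. Distances $|x-y|$ are taken in the sup norm. A {\it bond} $xy$ is a pair of nearest neighbours; it has a coupling $J_{xy}=J_{yx}\in[J_0,J_1]$.

A {\it current} $n$ assigns an integer $n_{xy}\geq0$ to each ordered pair of neighbours, in such a way that $n_x:=\sum_y n_{xy}=\sum_y n_{yx}$ for all $x$. Its probability is proportional to
\begin{equation}
\label{weight}
\prod_{(x,y)}\frac{J_{xy}^{n_{xy}}}{n_{xy}!}.
\end{equation}
We draw $n_{xy}$ directed {\it links} from $x$ to $y$. The set of links is $\caE$, and the link $e$ goes from its tail $e^-$ to its head $e^+$. A {\it pairing} is a permutation $\pi$ of $\caE$ with $(\pi e)^-=e^+$ for all $e$. Given $n$, we choose $\pi$ uniformly, so that incoming and outgoing links are matched uniformly and independently at each vertex. The {\it loops} are the cycles of $\pi$. Their lengths are $\ell_1\geq\ell_2\geq\dots$, followed by zeros.

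The pair $(n,\pi)$ has the weight \eqref{weight} times $\prod_x 1/n_x!$. After forgetting the labels of the links, this is the Symanzik-BFS loop gas for two-component spins \cite{BFS}, as presented in \cite[Section 2.3]{Uel} with $N=2$. The sum of \eqref{weight} is the partition function of the XY model with Gibbs factor $\exp\sum_{xy}2J_{xy}\cos(\varphi_x-\varphi_y)$.

We call an event {\it very likely} if its probability is at least $1-\e{-c\log^2L}$ for some $c>0$ and all large $L$. The constants $C$ depend on $d$ only, and $L^{o(1)}$ stands for a quantity bounded by a power of $\log L$. For any set $F$ of ordered pairs of neighbours,
\[
\bbE\, 2^{\sum_{F}n_{xy}}=\Bigl\langle\exp\sum_{F}J_{xy}\e{{\rm i}(\varphi_x-\varphi_y)}\Bigr\rangle_{\rm XY}\leq\e{J_1|F|}.
\]
It is therefore very likely that
\begin{equation}
\label{degrees}
\max_x n_x\leq\log^2L\qquad\text{and}\qquad|\caE|\leq CJ_1V.
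\end{equation}

\section{Universal behaviour on mesoscopic scales}
\label{sec universal}

Let $U_1,U_2,\dots$ be independent and uniform on $[0,1]$. The Poisson-Dirichlet distribution PD(1) is the law of the decreasing rearrangement $X=(X_1,X_2,\dots)$ of the numbers $U_i\prod_{j<i}(1-U_j)$.

\begin{theorem}
\label{thm}
For every $d\geq3$ there is $J_0=J_0(d)$ with the following property. Let $J_1\geq J_0$, $\eps\in(0,\frac12)$, and $\delta=\eps/20$. The loop soup can be coupled with a random variable $M$ and with a {\rm PD(1)} sequence $X$ that is independent of $M$, in such a way that the following claims are very likely.
\begin{enumerate}
\item For all $i\geq1$ simultaneously,
\[
\boxed{\;|\ell_i-MX_i|\leq L^{-\delta}\bigl(MX_i+L^{d-1+\eps}\bigr).\;}
\]
\item We have $V/4\leq M\leq CJ_1V$, and the total length of the loops longer than $L^{d-1+\eps}$ is $M(1+O(L^{-\delta}))$.
\end{enumerate}
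\end{theorem}

Dividing by $M$ and keeping finitely many $i$ gives Conjecture 2\,(1) of \cite{Uel} for this model, with $\vartheta=1$ and with $mV$ replaced by the actual mass of the long loops. The theorem also controls each of the roughly $(1-\eps)\log L$ loops above the threshold $L^{d-1+\eps}$. For $d=3$ this threshold is $L^{2+\eps}$. Neither translation invariance nor reflection positivity is needed.

Let us be clear about what is not proved. We only treat $N=2$ and low temperatures. We do not show that $M/V$ converges, nor that the law fails below $L^2$. For $d\geq4$ our threshold lies above the predicted one.

\section{Random pairings}
\label{sec pairings}

An {\it Eulerian graph} is a finite directed multigraph, possibly with self-loops, whose in-degrees and out-degrees agree. Pairings and loops are defined as above. The {\it walk} on an Eulerian graph moves at each step along a uniformly chosen outgoing link.

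\subsection{Reduction to a Markov chain}

\begin{lemma}
\label{lem walk}
Take a uniform pairing $\pi$ of an Eulerian graph. Independently, declare each link $e$ to be a {\rm pin} with probability $s_e$. Let $H$ be the union of the loops that contain a pin, and let $p$ be a link with $s_p=1$. Run the walk on $H$ from $p^+$, and kill it with probability $s_e$ each time it chooses a link $e$. Given $H$, the first pin among $\pi p,\pi^2p,\dots$ has the same law as the link on which the walk is killed.
\end{lemma}

\begin{proof}
Given $H$, the restriction of $\pi$ to $H$ is a uniform pairing conditioned on the event $F$ that each of its loops contains a pin. So we may take $H$ to be the whole graph and condition on $F$. By continuity we may assume that all $s_e>0$.

Let $\Pi(e,e')=1_{\pi e=e'}$ and $K=\bbE\Pi$; the latter is the transition matrix of the walk, viewed on links. The matrix $\Pi$ consists of independent blocks, one for each vertex. A minor of size at least two of a block has mean zero, as we see by exchanging two rows. The corresponding block of $K$ has rank one. Hence every minor of $\Pi$ has the same minor of $K$ as its mean, and
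\[
\bbE\det(I-A\Pi)=\det(I-AK)\qquad\text{for every matrix }A.
\]
Let $Z={\rm diag}(1-s_e)$. Since $\det(I-Z\Pi)=\prod_\gamma\bigl(1-\prod_{e\in\gamma}(1-s_e)\bigr)$, with $\gamma$ running over the loops, we get $\bbP(F)=\det(I-ZK)$. Differentiating in the entry $A(e,p)$ at $A=Z$ gives
\[
\bbE\Bigl[\det(I-Z\Pi)\,\bigl(\Pi(I-Z\Pi)^{-1}\bigr)(p,e)\Bigr]=\det(I-ZK)\,\bigl(K(I-ZK)^{-1}\bigr)(p,e).
\]
Multiply by $s_e$. The left side becomes the probability that $F$ holds and that the first pin is $e$. The right side becomes $\bbP(F)$ times the probability that the walk is killed on $e$.
\end{proof}

\begin{lemma}
\label{lem energy}
Suppose that the set of pins is a deterministic disjoint union $B\sqcup D$. Let $g(x)$ be the probability that the walk on $H$ from $x$ is killed in $B$. Then
\[
\sum_{e\in H}\bigl(g(e^+)-g(e^-)\bigr)^2\leq2|B|,\qquad\sum_{e\in D}g(e^+)^2\leq|B|.
\]
\end{lemma}

\begin{proof}
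Let $h(e)$ be 1 on $B$, 0 on $D$, and $g(e^+)$ elsewhere. Then $g(x)$ is the mean of $h$ over the links that leave $x$. Since $H$ is Eulerian,
\[
\sum_{e\in H}\bigl(h(e)-g(e^-)\bigr)^2=\sum_{e\in H}\bigl(h(e)^2-g(e^+)^2\bigr)\leq|B|-\sum_{e\in D}g(e^+)^2.
\]
It follows that $\sum_{e\notin B\cup D}(g(e^+)-g(e^-))^2+\sum_{e\in D}(g(e^-)^2+g(e^+)^2)\leq|B|$. Each link of $B$ contributes at most 1 to the first sum of the lemma.
\end{proof}

\subsection{Negative correlations}

A {\it switch} is a random permutation that equals a fixed transposition with some probability, and the identity otherwise. A uniform permutation of $r$ elements is a product of independent switches. Indeed, apply $(i\;r)$ with probability $1/(i+1)$ for $i=1,\dots,r-1$, and then permute the first $r-1$ positions uniformly.

For a set $P$ and $e\in P$, let $\sigma_P(e)$ be the first element of $P$ among $\pi e,\pi^2e,\dots$. This defines the permutation induced by $\pi$ on $P$. The next statement is a form of \cite[Lemma 2.1]{Kli}, and we use the entropy method of that article.

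\begin{lemma}
\label{lem neg}
Let $\pi$ be a product of fixed permutations and of independent switches on a finite set. For $S,B\subset P$,
\[
\bbP\bigl(\sigma_P(S)\subset B\bigr)\leq\prod_{e\in S}\bbP\bigl(\sigma_P(e)\in B\bigr).
\]
\end{lemma}

\begin{proof}
Write $S=\{e_1,\dots,e_r\}$ and follow each $e_i$ through the successive factors of $\pi$ until it reaches $\sigma_P(e_i)$. A switch has two entries, and by injectivity each entry is used at most once by all these trajectories together. Let $T_i$ be the record of the switches met by trajectory $i$, with their values. Let $\Omega=\{\sigma_P(S)\subset B\}$, which we may assume has positive probability, and let $\bbP'=\bbP(\cdot|\Omega)$. Let $h_i$ be the relative entropy of the law of $T_i$ under $\bbP'$ with respect to its law under $\bbP$. Then $h_i\geq-\log\bbP(\sigma_P(e_i)\in B)$.

By the chain rule, $h_i$ is the $\bbP'$-expectation of a sum over the first arrivals of trajectory $i$ at switches $v$. The term for $v$ is the relative entropy of the $\bbP'$-law of $v$, given the record so far, with respect to the original law of $v$. By convexity, the expectation can only increase under further conditioning. We condition on whether one of the trajectories $1,\dots,i-1$ visits $v$; if none does, we also condition on $T_1,\dots,T_{i-1}$.

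The first of these events, together with the record so far, is determined by the switches other than $v$. On it, the two entries of $v$ are used by two different trajectories. Changing $v$ exchanges their endpoints and does not affect $\Omega$, so the term vanishes. The remaining terms are exactly those of the chain rule for $(T_1,\dots,T_r)$. Thus $\sum_ih_i$ is at most the relative entropy of $\bbP'$ with respect to $\bbP$, which is $-\log\bbP(\Omega)$.
\end{proof}

\section{Geometry of the long loops}
\label{sec geometry}

Let $n_0$ be the integer with $\log^2L\leq2^{n_0}<2\log^2L$, and let $r_0=2\cdot4^{n_0}=L^{o(1)}$. A {\it cluster} of a set of vertices is a connected component for the adjacency $|x-y|=1$. Unless we speak of clusters, connectedness refers to bonds.

\subsection{Holes}

A finite cluster $W\subset\bbZ^d$ has a {\it hull} $\hat W$, the complement of the infinite component of $\bbZ^d\setminus W$. Let $\partial W$ consist of the vertices outside $\hat W$ at distance 1 from $W$. This set is connected \cite[Lemma 2.23]{Kes}, \cite{Tim}, and every path that leaves $\hat W$ does so through $\partial W$. The same applies on the torus to clusters of diameter less than $r_0$.

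Consider a subset of $\Lambda$ whose clusters all have diameter less than $r_0$. Let $G$ be the complement of the union of their hulls, and call the components of $\Lambda\setminus G$ {\it holes}. Set $R_x=0$ for $x\in G$. For $x\notin G$, let $R_x-1$ be the largest diameter of a cluster whose hull contains $x$.

\begin{lemma}
\label{lem holes}
The set $G$ is connected, and holes have diameter less than $r_0$. Every function $f$ on $G$ has an extension $\tilde f$ to $\Lambda$, with the same range, such that
\[
\sum_{xy}\frac{(\tilde f(x)-\tilde f(y))^2}{(1+R_x+R_y)^{2d}}\leq C\sum_{xy\subset G}(f(x)-f(y))^2.
\]
\end{lemma}

\begin{proof}
The connected set $\partial W$ avoids all clusters. If it meets a hull $\hat W'$, it therefore lies inside it, and $\hat W\subsetneq\hat W'$. So $\partial W\subset G$ whenever $\hat W$ is maximal. Each hole lies in a maximal hull $\hat W$ and has its neighbours in $\partial W$. Paths can be rerouted along $\partial W$, so $G$ is connected.

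On the hole, let $\tilde f$ equal the value of $f$ at a fixed point of $\partial W$. Put $R=1+{\rm diam}\,W$. At most $CR^d$ bonds leave $\hat W$. Across each of those that leave such a hole, the squared increment of $\tilde f$ is at most $CR^d\sum_{xy\subset\partial W}(f(x)-f(y))^2$. Finally, a bond lies in $\partial W$ for at most $3^d$ clusters $W$.
\end{proof}

The mean-zero Green function of the torus is bounded in absolute value by $C(1+|x|)^{2-d}\leq C(1+|x|)^{-1}$. Hence for each probability measure $\mu$ on $\Lambda$ there is a flow $\phi$ such that, for all $f$ with spatial average $\bar f$,
\begin{equation}
\label{flow}
\mu(f)-\bar f=\sum_{xy}\phi_{xy}(f(x)-f(y)),\qquad\sum_{xy}\phi_{xy}^2\leq CI(\mu),
\end{equation}
where $I(\mu)=\sum_{x,y}\mu(x)\mu(y)(1+|x-y|)^{-1}$.

\subsection{Long loops fill the torus}

Given a set $H$ of links, call a vertex {\it bad} if some bond at it carries no link of $H$. We say that $H$ is {\it regular} if all clusters of bad vertices have diameter less than $r_0$.

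\begin{proposition}
\label{prop geometry}
There is $J_0(d)$ such that the following holds for every $\eta>0$. Mark each link independently with probability $u\in[L^{-d+\eta},\frac12]$. For $Y\subset\caE$, let $H_Y$ be the set of links $e$ such that $e,\pi^{-1}e,\pi^{-2}e,\dots$ reaches a marked link outside $Y$ before it meets $Y$. It is very likely that $H_Y$ is regular for all $Y$ with $|Y|\leq2$, and that $|H_\emptyset|\geq V/2$.
\end{proposition}

\begin{proof}
The law is invariant under reversal of all links, so we may replace $\pi^{-1}$ by $\pi$. We will choose a small $\alpha>0$, then an even $\kappa\geq16$, and then $J_0$, all depending on $d$ only.

\smallskip
{\it Step 1: the current in terms of switches.}
Condition on the net currents $n_{xy}-n_{yx}$. The variables $j_{xy}=\min(n_{xy},n_{yx})$ are then independent, with weights $J_{xy}^{2j}/(j!(j+m)!)$, where $m=|n_{xy}-n_{yx}|$. Let $z_{m,i}$ be the positive zeros of the Bessel function of order $m$. The product formula \cite[\S15.41]{Wat}
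\[
\sum_{j\geq0}\frac{w^j}{j!(j+m)!}=\frac1{m!}\prod_{i\geq1}\Bigl(1+\frac{4w}{z_{m,i}^2}\Bigr)
\]
shows that $j_{xy}$ is a sum of independent Bernoulli variables with parameters $4J_{xy}^2/(4J_{xy}^2+z_{m,i}^2)$. Choose $J_0$ so that these parameters exceed $1-\alpha/2$ for all $m<\kappa$ and $i\leq\kappa$.

If $m\geq\kappa$, we condition on $j_{xy}$ and we {\it designate} $\kappa$ links of the bond. If $m<\kappa$, we condition on the Bernoulli variables with $i>\kappa$. Each of the first $\kappa$ variables is represented by two links with tails $x$ and $y$. They are the links $x\to y$ and $y\to x$ if the variable is 1, and they are {\it idle} self-loops if it is 0. We designate the one with tail $x$, for a fixed endpoint $x$ of the bond.

We obtain a deterministic set of links $\caE^+\supset\caE$, with $\kappa$ designated links for each bond. Let $\pi$ now be a uniform pairing of this enlarged Eulerian graph. Skipping the idle links gives back a uniform pairing of $\caE$. A Bernoulli variable exchanges the heads of two links, so $\pi$ is a product of a fixed permutation and of independent switches.

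Let $D_0$ be the set of designated links that are marked and not idle, and condition on $D_0$ too. The switches remain independent, and each designated link is idle with probability at most $\alpha$. It is very likely that $|\caE^+|\leq V^2$ and that $D_0$ has at least $k_0+2$ distinct heads, where $k_0=\lceil L^{\eta/2}\rceil$. We assume this, and all probabilities in the rest of the proof are conditional ones.

\smallskip
{\it Step 2: sparse sets.}
Call $W\subset\Lambda$ {\it sparse} if $|W|\leq2\log^2L$ and if, for all $x\in W$ and $r\geq1$, at most $\sqrt{3r}$ points of $W$ are within distance $r$ of $x$. Then $\sum_{y\in W}(1+|x-y|)^{-1}\leq C$ for $x\in W$, and no bond has both endpoints in $W$. A set $S$ of designated links is {\it sparse} if it is obtained by choosing at most four links on the bonds at each point of a sparse set.

A {\it $0$-set} rooted at $x$ is $\{x\}$. For $1\leq n\leq n_0$, an {\it $n$-set} rooted at $x$ is the union of two $(n-1)$-sets, rooted at $x$ and at some $y$ with $|x-y|=4^n$. An $n$-set lies within distance $\frac43 4^n$ of its root, so its two halves are at distance at least $4^n/3$. It follows that it has $2^n$ points and that it is sparse. The number $N_n$ of $n$-sets with a given root satisfies $N_n\leq(3\cdot4^n)^dN_{n-1}^2$, whence $N_n\leq C^{2^n}$. By induction on $n$, each point of a cluster of diameter at least $2\cdot4^n$ is the root of an $n$-set contained in the cluster.

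For $D,Y\subset\caE^+$, let $H(D,Y)$ be the set of links $e$ such that $e,\pi e,\pi^2e,\dots$ reaches $D\setminus Y$ before it meets $Y$. We claim that for $D\supset D_0$, $|Y|\leq2$, and every sparse $S$ disjoint from $Y$,
\begin{equation}
\label{claim}
\bbP\bigl(S\cap H(D,Y)=\emptyset\bigr)\leq\alpha^{|S|}.
\end{equation}

Let us first see what \eqref{claim} implies for a given pair $(D,Y)$. Call a designated link {\it defective} if it is idle or lies outside $H(D,Y)$. Call a vertex {\it weak} if some bond at it has at least $\kappa/2$ defective links. At each point of a sparse set $W$, choose a uniform bond and four distinct designated links on it, uniformly. If all points of $W$ are weak, all the chosen links are defective with probability at least $C^{-|W|}$. In that case half of them are idle, or half of them lie outside $H(D,Y)$. Therefore
\begin{equation}
\label{weak}
\bbP(\text{all points of $W$ are weak})\leq\alpha^{-|Y|}(C\alpha^2)^{|W|}.
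\end{equation}
Let $\mathcal S$ be the event that all weak clusters have diameter less than $r_0$. For small $\alpha$, counting $n_0$-sets gives
\begin{equation}
\label{small}
\bbP(\mathcal S^c)\leq\alpha^{-2}V2^{-\log^2L}.
\end{equation}
On $\mathcal S$ we define $G$ and $R_x$ from the weak vertices. Suppose that $Y=\emptyset$, and that $x$ lies in the hull of a weak cluster with diameter in $[2\cdot4^n,2\cdot4^{n+1})$; we count diameters 0 and 1 with $n=0$. Then a weak $n$-set is rooted within distance $2\cdot4^{n+1}$ of $x$, which has probability at most $C4^{nd}(C\alpha^2)^{2^n}$. Summing over $n<n_0$, we get
\begin{equation}
\label{moments}
\bbP(\mathcal S,\,x\notin G)\leq C\alpha^2,\qquad\bbE\bigl[1_{\mathcal S}(1+R_x)^{2d}\bigr]\leq C.
\end{equation}

\smallskip
{\it Step 3: proof of \eqref{claim}.}
We use downward induction on $D$. The claim is trivial if $S$ is empty or meets $D$, and in particular if $D=\caE^+$. Otherwise let $B=S\cup Y$ and $P=D\cup B$. Since $P\supsetneq D$, the bounds \eqref{small} and \eqref{moments} are available for $H=H(P,\emptyset)$, the union of the loops that meet $P$.

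Let $g$ be the function of Lemma \ref{lem energy} for the pins $B\sqcup(D\setminus Y)$, with $g=0$ at vertices not visited by $H$. The event in \eqref{claim} implies that $\sigma_P(S)\subset B$. We apply Lemma \ref{lem neg}, then Lemma \ref{lem walk} given the Bernoulli variables, and then the inequality of arithmetic and geometric means. This gives
\[
\bbP\bigl(S\cap H(D,Y)=\emptyset\bigr)\leq\Bigl(\frac1{|S|}\sum_{e\in S}\bbE\,g(e^+)\Bigr)^{|S|}\leq\bigl(2\,\bbE\,\mu_1(g)\bigr)^{|S|}.
\]
Here $\mu_1$ is uniform on the $2|S|$ endpoints, counted with multiplicity, of the bonds of the links in $S$. By sparseness, $I(\mu_1)\leq C/|S|$. Let $\mu_2$ be uniform on $k_0$ distinct heads of links in $D_0\setminus Y$. Then $I(\mu_2)\leq Ck_0^{-1/d}$, and $\mu_2(g)\leq(|B|/k_0)^{1/2}$ by Lemma \ref{lem energy}.

On $\mathcal S$, each bond in $G$ carries at least $\kappa/2$ links of $H$ between its endpoints. Lemma \ref{lem energy} gives $\sum_{xy\subset G}(g(x)-g(y))^2\leq4|B|/\kappa$. Let $\tilde g$ be the extension of $g|_G$ from Lemma \ref{lem holes}, and let $\phi$ be the difference of the flows \eqref{flow} for $\mu_1$ and $\mu_2$. By the Cauchy-Schwarz inequality,
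\[
|\mu_1(\tilde g)-\mu_2(\tilde g)|\leq\Bigl(\frac{C|B|}\kappa\sum_{xy}\phi_{xy}^2(1+R_x+R_y)^{2d}\Bigr)^{1/2}.
\]
The measures and the flow are deterministic, and $|\mu_i(g)-\mu_i(\tilde g)|\leq\mu_i(\Lambda\setminus G)$. Moreover $|B|\leq3|S|\leq24\log^2L$. Taking expectations and using \eqref{small} and \eqref{moments}, we find
\[
2\,\bbE\,\mu_1(g)\leq C\alpha^2+C\kappa^{-1/2}+o(1),
\]
uniformly in $D,Y,S$. The right side is at most $\alpha$ if $\alpha$ is small, $\kappa$ is large, and $L$ is large. This proves \eqref{claim}.

\smallskip
{\it Step 4: conclusion.}
The non-idle links of $H(D_0,Y)$ belong to $H_Y$, so vertices that are bad for $H_Y$ are weak for $(D_0,Y)$. Regularity follows from \eqref{small} and a union bound over $Y$.

Finally, take $Y=\emptyset$ and suppose that more than half of the vertices are weak. A uniform translate of a fixed $n_0$-set $W$ then has at least a quarter of its points weak, with probability at least $\frac13$. By \eqref{weak}, our supposition has probability at most $3\cdot2^{|W|}(C\alpha^2)^{|W|/4}$, which is at most $3\cdot2^{-\log^2L}$ for small $\alpha$. Each vertex that is not weak is the tail of a link of $H_\emptyset$.
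\end{proof}

\subsection{The walk on a regular graph}

From now on we fix
\begin{equation}
\label{parameters}
\eta=\frac\eps{10},\qquad\rho=L^{d-1+3\eta},\qquad t=L^{d-1+5\eta},\qquad k=\lceil\log^2L\rceil.
\end{equation}

\begin{lemma}
\label{lem mixing}
Let $H$ be a regular Eulerian graph with vertices in $\Lambda$ and degrees at most $\log^2L$. Assume that all its links, except at most two, join neighbours. Let $p\in H$. Run the walk from $p^+$ until it chooses $p$, and kill it on each other link with probability $1/\rho$. The following events have probability $o(1)$, uniformly in $H$, $p$, and $A$:
\begin{enumerate}
\item the walk is killed on a link whose tail is within distance $L^{1-\eta}$ of $p^+$;
\item the walk is killed without having visited $A$, where $A$ is a given nearest-neighbour path whose endpoints are at distance more than $L^{1-\eta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
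Define $G$ from the bad vertices. Every bond in $G$ carries a link, so $G$ lies in a single component $H_*$ of $H$. Any other component lies in at most three holes and has $L^{o(1)}$ links. If $p$ belongs to such a component, the mean return time to $p$ is $L^{o(1)}$ by Kac's formula, and the walk is killed with probability at most $L^{o(1)}/\rho$.

Now let $p\in H_*$. We may ignore the stopping at $p$. For $f$ on the vertices of $H_*$, put $\caD(f)=\sum_{e\in H_*}(f(e^+)-f(e^-))^2$ and $\|f\|^2=\sum_{e\in H_*}f(e^-)^2$. Join each vertex of $H_*$ to $G$ by a shortest undirected path in $H_*$. Such a path visits at most three holes, so it has length $L^{o(1)}$. A path that uses a given link starts in a hole that contains an endpoint of this link or of an exceptional link. So each link is used by $L^{o(1)}$ paths. Together with Lemma \ref{lem holes}, this gives for every constant $c$
\begin{equation}
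\label{transfer}
\begin{split}
&\sum_{xy}(\tilde f(x)-\tilde f(y))^2\leq L^{o(1)}\caD(f),\\
&\|f-c\|^2\leq L^{o(1)}\Bigl(\caD(f)+\sum_{x\in\Lambda}(\tilde f(x)-c)^2\Bigr).
\end{split}
\end{equation}
Let $c$ be the spatial average of $\tilde f$. The Poincar\'e inequality on the torus yields
\begin{equation}
\label{gap}
\|f-c\|^2\leq L^{2+o(1)}\caD(f).
\end{equation}

Suppose next that $f$ vanishes on $A$. No piece of $A$ of diameter $r_0$ fits in a hole. Hence $A\cap G$ contains $m\geq L^{1-\eta}/(2r_0)$ points whose distances to the start of $A$ are all different. The uniform measure $\mu$ on these points satisfies $I(\mu)\leq Cm^{-1}\log m$ and $\mu(\tilde f)=0$. By \eqref{flow} and \eqref{transfer}, $c^2\leq L^{-1+\eta+o(1)}\caD(f)$. Since $|H_*|\leq V\log^2L$ and $d\geq3$, we obtain
\begin{equation}
\label{dirichlet}
\|f\|^2\leq L^{d-1+\eta+o(1)}\caD(f).
\end{equation}

Let $(\xi_s)$ be the continuous-time walk on $H_*$ with jump rate $1-1/\rho$, and let $\tau$ be an independent exponential time with mean $\rho$. The vertices visited by the killed walk are distributed as those of $(\xi_s)_{s\leq\tau}$, and the tail of the killing link corresponds to $\xi_\tau$. As $H_*$ is Eulerian, the degrees give a stationary measure, and the Dirichlet form for $\|\cdot\|$ is at least $\caD/4$. Reversibility is not needed to deduce exponential decay in $\|\cdot\|$ from \eqref{gap} and \eqref{dirichlet}. Passing to pointwise bounds costs a power of $L$.

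Let $T=L^{d-1+2\eta}$. We conclude that $\xi_s$ is within $o(1)$ of its stationary law for all $s\geq T$, and that $A$ is visited before time $T$ with probability $1-o(1)$. Further, $\bbP(\tau\leq T)\leq L^{-\eta}$. Finally $|G|\geq V/L^{o(1)}$, so a ball of radius $L^{1-\eta}$ has stationary mass at most $L^{-d\eta+o(1)}$.
\end{proof}

\section{Split-merge moves between distant links}
\label{sec split}

Independently of the loop soup, declare each link to be a {\it stop} with probability $1/\rho$, and {\it mark} each stop with probability $\rho/t$. Marks have density $1/t\geq L^{-d+\eta}$, so Proposition \ref{prop geometry} applies to them.

\subsection{Any two long arcs meet}

Fix two links $a\neq b$ and regard them as stops. Let $a_0=a,a_1,a_2,\dots$ be the successive stops along the loop of $a$, and define $b_0,b_1,\dots$ in the same way. The pair $(a,b)$ is {\it open} if none of $a_1,\dots,a_k,b_1,\dots,b_k$ is marked or equal to $a$ or $b$.

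The $i$th {\it segment} of $a$ consists of the links from $a_i$ up to, but not including, $a_{i+1}$. Its {\it trace} is the sequence of their heads. For an open pair, the $2k$ segments with $0\leq i<k$ have no link in common. We call the index $i$ {\it good} if the trace of the $i$th segment of $a$ meets the chronological loop erasure of the trace of the $i$th segment of $b$.

\begin{lemma}
\label{lem meet}
It is very likely that every open pair has a good index $i<k$.
\end{lemma}

\begin{proof}
Fix a current that satisfies \eqref{degrees}, and fix $a\neq b$. Let $\mathcal A$ be the event that $H_{\{a,b\}}$ is regular. In round $i=0,\dots,k-1$, we reveal the $i$th segment of $b$ together with $b_{i+1}$, and then the $i$th segment of $a$ together with $a_{i+1}$. We {\it halt} as soon as one of these final stops is marked or equal to $a$ or $b$.

Until we halt, the revealed links form two disjoint paths that start with $a$ and $b$. Contract them into single links $\hat a$ and $\hat b$. Given the past, we have a uniform pairing of the contracted Eulerian graph, whose other links are independently stops with probability $1/\rho$.

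Take the stops and $\hat a,\hat b$ as pins, and let $H$ be the union of the pinned loops. We claim that $H\supset H_{\{a,b\}}$. No revealed link other than $a,b$ is marked. So a link of $H_{\{a,b\}}$ is unrevealed, and its loop contains an unrevealed marked link, which is a pin. This proves the claim. On $\mathcal A$, the graph $H$ therefore satisfies the assumptions of Lemma \ref{lem mixing}, and this remains true if pins are added.

Apply Lemma \ref{lem walk} and Lemma \ref{lem mixing}\,(1) with $p=\hat b$. Except with conditional probability $o(1)+\bbP(\mathcal A^c|\text{past})$, either we halt, or the endpoints of the next trace of $b$ are at distance more than $L^{1-\eta}$. In the latter case let $A$ be its loop erasure. Update $\hat b$, and add to the pins all the links with tail in $A$. Now apply Lemma \ref{lem walk} and Lemma \ref{lem mixing}\,(2) with $p=\hat a$. Except with conditional probability $o(1)+\bbP(\mathcal A^c|\text{past})$, either we halt, or the next trace of $a$ visits $A$. (Additional pins only lower the probabilities in Lemma \ref{lem mixing}.)

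As long as the martingale $\bbP(\mathcal A^c|\text{past})$ stays below $\frac1{10}$, each round thus halts or gives a good index with probability at least $\frac12$. By Doob's inequality,
\[
\bbP\bigl((a,b)\text{ is open and has no good index }i<k\,\big|\,n\bigr)\leq2^{-k}+10\,\bbP(\mathcal A^c|n).
\]
Sum over the $O(V^2)$ pairs, average over $n$, and use Proposition \ref{prop geometry}.
\end{proof}

\subsection{The induced permutation is uniform}

Let $Q$ be the set of marked links $a$ such that none of the next $k$ stops along the loop of $a$ is marked. Any two distinct links of $Q$ form an open pair.

\begin{proposition}
\label{prop uniform}
There is a coupling in which $\sigma_Q$ is very likely equal to a permutation that, given $(n,Q)$, is uniform on the permutations of $Q$.
\end{proposition}

\begin{proof}
Let $a\neq b$ belong to $Q$, and suppose that there is a good index $i<k$. Take the smallest one. Let $(v_0,v_1,\dots)$ be the loop erasure of the trace of the $i$th segment of $b$, and let $v_r$ be the first of these vertices that lies on the trace of the $i$th segment of $a$. Let $e$ and $e'$ be the last links with head $v_r$ in the segments of $a$ and $b$ respectively. Exchange $\pi e$ and $\pi e'$. This gives another pairing, and we leave the current, the stops, and the marks as they are. Call this map $\Phi_{ab}$.

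The stops after $a$ become $a_1,\dots,a_i,b_{i+1},\dots,b_k,\dots$, and similarly for $b$. Thus $a$ and $b$ remain in $Q$. The path from any other marked link to the next marked link is unchanged. So $Q$ is preserved, and $\sigma_Q$ becomes $\sigma_Q\circ(a\;b)$.

Let us check that $\Phi_{ab}$ is an involution; this is Fomin's argument \cite{Fom}. The segments with index below $i$ are unchanged. Both exchanged pieces of the $i$th traces avoid $v_0,\dots,v_r$. For the piece of $b$ this holds because it follows the last visit to $v_r$, which comes after the last visits to $v_0,\dots,v_{r-1}$. For the piece of $a$ it follows from the choices of $r$ and $e$. Hence the new loop erasure for $b$ still begins with $v_0,\dots,v_r$, and $v_r$ is still its first vertex on the trace of $a$. The same links $e,e'$ are selected, and a second application restores $\pi$.

Let $\Phi_{ab}$ be the identity if there is no good index. Pairings are uniform and independent of the stops and marks, so $\Phi_{ab}$ preserves the conditional law given $(n,Q)$. Let $\theta(n,Q)$ be the conditional probability that the event of Lemma \ref{lem meet} fails. Given $(n,Q)$, the laws of $\sigma_Q$ and $\sigma_Q\circ(a\;b)$ are within $\theta(n,Q)$ in total variation, for all $a,b\in Q$.

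Every permutation $\tau$ of $Q$ is a product of at most $|Q|$ transpositions. So the laws of $\sigma_Q$ and $\sigma_Q\circ\tau$ are within $|Q|\,\theta(n,Q)$. Averaging over $\tau$, the same bound holds for the distance to the uniform law. We conclude with Lemma \ref{lem meet} and \eqref{degrees}.
\end{proof}

\section{Random partitions and the Poisson-Dirichlet distribution}
\label{sec PD}

We now prove Theorem \ref{thm}, with $M=t|Q|$. Let $\ell_*=tL^{3\eta}=L^{d-1+8\eta}$.

\subsection{Measuring lengths}

It is very likely that every loop $\gamma$, of length $\ell(\gamma)$, satisfies
\begin{equation}
\label{lengths}
\bigl|\,t\,|\gamma\cap Q|-\ell(\gamma)\bigr|\leq2L^{-\eta}\ell(\gamma)+2\ell_*.
\end{equation}
To see this, fix $(n,\pi)$ satisfying \eqref{degrees}. The following binomial estimates each fail with probability at most $\exp(-L^{\eta/2})$, so a union bound over the loops is harmless.

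If $\ell(\gamma)<\ell_*$, the loop has at most $2L^{3\eta}$ marks, and \eqref{lengths} holds. If $\ell=\ell(\gamma)\geq\ell_*$, it has $(1\pm L^{-\eta})\ell/t$ marks, and between $\ell/2\rho$ and $2\ell/\rho$ stops. Given the stops, each one is marked but outside $Q$ with probability at most $k(\rho/t)^2$. The mean number of such stops is therefore at most $2kL^{-2\eta}\ell/t$. Each of these events depends on $k+1$ consecutive marks, so we can divide them into $2k+1$ classes of independent events. Chernoff's bound in each class shows that at most $L^{-\eta}\ell/t$ of them occur. This proves \eqref{lengths}.

Summing the numbers of marks over all links gives $M\leq CJ_1V$. For the lower bound, apply Proposition \ref{prop geometry} to independent marks of density $L^{-d+\eta}$. It is very likely that there are at most $CJ_1L^\eta$ of them, and that their loops have total length at least $V/2$. Those shorter than $\ell_*$ contribute at most $CJ_1L^\eta\ell_*=o(V)$. So the loops of length at least $\ell_*$ have total length at least $V/3$. Each of them satisfies $t|\gamma\cap Q|\geq(1-2L^{-\eta})\ell(\gamma)$, whence $M\geq V/4$.

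\subsection{Stick breaking}

Let $q=|Q|$, and let $U_1,U_2,\dots$ be independent uniform variables, independent of $(n,Q)$. The cycle lengths of a uniform permutation of $q$ elements can be generated as
\[
\lambda_i=\lceil q_{i-1}U_i\rceil,\qquad q_i=q_{i-1}-\lambda_i=\lfloor q_{i-1}(1-U_i)\rfloor,\qquad q_0=q.
\]
By Proposition \ref{prop uniform}, we can couple so that the nonzero $\lambda_i$ are very likely the nonzero numbers $|\gamma\cap Q|$. Let $X$ be the PD(1) sequence built from the same $U_i$. It is independent of $M$.

Put $q_i'=q\prod_{j\leq i}(1-U_j)$. By induction, $0\leq q_i'-q_i\leq i$. Since $\bbE[q_k'|q]=q2^{-k}$, it is very likely that $q_k'<1$. In that case $|\lambda_i-(q_{i-1}'-q_i')|\leq k$ for every $i$. This bound survives decreasing rearrangement, and so does \eqref{lengths}. As $tk\leq\ell_*$, we obtain
\[
|\ell_i-MX_i|\leq2L^{-\eta}\ell_i+3\ell_*\qquad\text{for all }i.
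\]
Since $\ell_*=L^{-2\eta}L^{d-1+\eps}$ and $\delta=\eta/2$, this implies claim (1) for large $L$.

Finally, $q_k'<1$ gives $M\sum_{i>k}X_i<t$. By claim (1), only the first $k$ loops can be longer than $L^{d-1+\eps}$. Summing claim (1) over $i\leq k$ shows that these long loops have total length $M+O(L^{-\delta}M+kL^{d-1+\eps})$. Because $M\geq V/4$ and $\eps<\frac12$, this completes claim (2). \qed

\section{Consequences of the mesoscopic Poisson-Dirichlet law}
\label{sec conseq}

\begin{corollary}
Under the assumptions of Theorem \ref{thm}, let $L^{d-1+\eps}\leq x_L=o(V)$. As $L\to\infty$:
\begin{enumerate}
\item The point process $\{\ell_i/x_L\}$ converges in law, in the vague topology on $(0,\infty)$, to the Poisson process with intensity $\dd y/y$.
\item For fixed $A>1$, the mean number of loops with length in $(x_L,Ax_L]$ tends to $\log A$.
\item If $K_L$ is the number of loops longer than $x_L$, then
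\[
\frac{K_L-\log(V/x_L)}{\sqrt{\log(V/x_L)}}
\]
converges in law to a standard Gaussian.
\end{enumerate}
\end{corollary}

\begin{proof}
We use two properties of PD(1). Its intensity is $\dd y/y$ on $(0,1)$. Its restriction to $(0,\beta]$ differs from the Poisson process with this intensity by a total variation distance that tends to 0 with $\beta$ \cite{ABT}.

The Poisson process is scale invariant, $M$ is independent of $X$, and $x_L/M\to0$. So $\{MX_i/x_L\}$ converges to it. By Theorem \ref{thm}, the points $\ell_i/x_L$ and $MX_i/x_L$ differ by $o(1)$ on compact sets. This gives (1).

For (2), the same comparison bounds the count above and below by counts of the $X_i$, with means $\log A+o(1)$. The exceptional event is negligible, since the number of loops is at most $|\caE|$ and $\bbE|\caE|^2=O(V^2)$.

For (3), $K_L$ very likely lies between the numbers of $X_i$ that exceed two constant multiples of $x_L/V$. At most $1/\beta$ of the $X_i$ exceed $\beta$. The claim follows from the central limit theorem for Poisson variables, on letting $\beta\to0$ after $L\to\infty$.
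\end{proof}

In three dimensions, part (2) confirms the prediction of \cite{NCSOS} at every scale $L^a$ with $2<a<3$. Part (3) shows that $(3-a)\log L$ loops are longer than $L^a$, up to Gaussian fluctuations of order $\sqrt{\log L}$. Their mesoscopic statistics do not depend on the couplings.

The threshold $L^{d-1}$ has a simple origin. A curve of diameter $L$ has capacity at least of order $L/\log L$, so a walk finds it in about $V/L$ steps. This equals the diffusive time exactly when $d=3$. Reaching $L^2$ in higher dimensions would require a different argument. So would other values of $N$, since Lemmas \ref{lem walk} and \ref{lem neg} use the independence of the pairings.

\renewcommand{\refname}{\small References}
\end{document}
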